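\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\prt}{par}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
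\newtheorem{example}[theorem]{Example}

\title[The Tate--Shafarevich group modulo squares]{A local formula for the order of the Tate--Shafarevich group modulo squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If the Tate--Shafarevich group of a principally polarized abelian variety is finite, then its order is a square or twice a square. For Jacobians, Poonen and Stoll decided between the two cases by a sum of local terms. We obtain such a formula for every principally polarized abelian variety over a global field of characteristic different from $2$ and $3$. The local terms depend on an invariant differential form and on an odd function on the $3$-torsion, and they are explicit at the places of good reduction prime to $6$. The proof identifies the obstruction to such a formula with a class in the third cohomology of $\Sp_{2g}(\F_3)$.
\end{abstract}

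\maketitle

\tableofcontents

\section{Introduction and statement of the main results}

Let $A$ be a principally polarized abelian variety (ppav) of dimension $g$ over a global field $K$. Write $\Sha_{nd}(A)$ for the quotient of its Tate--Shafarevich group by the maximal divisible subgroup, and put
$$\prt(A)=\dim_{\F_2}\Sha_{nd}(A)[2] \bmod 2.$$
If $\Sha(A)$ is finite, then its order is a square when $\prt(A)=0$ and twice a square when $\prt(A)=1$. Poonen and Stoll \cite{PS} discovered that both cases occur. They also proved that, for the Jacobian of a curve, $\prt(A)$ is the parity of the number of \emph{deficient} places, that is, of the places $v$ at which the curve has no $K_v$-rational divisor of degree $g-1$. This criterion is a basic ingredient of the work on the parity conjecture for abelian surfaces \cite{DM}.

A general ppav of dimension at least $4$ is not a Jacobian. Morgan \cite{Mo} found a local formula for the change of $\prt(A)$ under a quadratic twist. In the introduction to that paper he recorded the following problem as open.

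\medskip
{\bf Problem N:} {\em Decide whether $\prt(A)$ is a sum of local terms for an arbitrary ppav $A$.}
\medskip

We will see that the obstruction to such a formula is a cohomology class on the moduli stack $\A_g$ of ppavs. Thus Problem N leads to a question which is essentially topological.

\medskip
{\bf Problem T:} {\em Compute this class, and find data on $A$ which trivialize it.}
\medskip

Although Problem N concerns the prime $2$, the required data involve the points of order $3$. All fields in this paper have characteristic different from $2$ and $3$. A \emph{framing} of a ppav $A$ over a field $F$ is a pair $(\alpha,y)$, defined over $F$, in which
\begin{itemize}
\item $\alpha$ is a non-zero invariant differential $g$-form on $A$;
\item $y$ is a nowhere vanishing function on $A[3]\setminus\{0\}$ with $y(-x)=-y(x)$.
\end{itemize}
Let $R$ be the \'etale $F$-algebra of even functions on $A[3]\setminus\{0\}$. Framings always exist, we have $y^2\in R^*$, and every other framing is of the form $(u\alpha,sy)$ with $u\in F^*$ and $s\in R^*$.

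For a local field $F$, let $(\,,)_F$ be the quadratic Hilbert symbol with values in $\Z/2$, and let $(\,,)_R$ be the sum of the symbols of the factors of $R$. Suppose that $A$ has good reduction and that the residue characteristic is at least $5$. We then call a framing \emph{integral} if $\alpha$ generates the invariant $g$-forms on the N\'eron model and $y^2$ is a unit.

\begin{theorem}\label{main}
One can attach an element $\delta_F(A,\alpha,y)\in\Z/2$ to every isomorphism class of framed ppavs over every local field $F$, in such a way that the following hold.
\begin{enumerate}
\item For every framed ppav over every global field $K$,
$$\prt(A)=\sum_v \delta_{K_v}(A,\alpha,y),$$
and almost all terms of the sum vanish.
\item $\delta_F(A,u\alpha,sy)=\delta_F(A,\alpha,y)+(-3,u)_F+(y^2,s)_R$.
\item $\delta_F(A,\alpha,y)=0$ if the framing is integral.
\item $\delta_F$ is locally constant on the $F$-points of any algebraic family of framed ppavs, and $\delta_{F'}=[F':F]\,\delta_F$ for a finite extension $F'/F$.
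\end{enumerate}
\end{theorem}

The framing plays the role that a differential plays in the Birch--Swinnerton-Dyer formula. Each term depends on it, by the explicit rule (2), and the sum does not. Properties (2) and (3) determine all but finitely many terms.

\begin{corollary}\label{explicit}
Let $(A,\alpha,y)$ be a framed ppav over a global field $K$. Let $S$ be a finite set of places which contains the archimedean places, those dividing $6$, and those of bad reduction.

(1) We have
$$\prt(A)=\sum_{v\in S}\delta_{K_v}(A,\alpha,y)+\sum_{\substack{v\notin S\\ Nv\equiv 2\ (3)}}\ord_v\alpha+\sum_w \tfrac12\ord_w(y^2).$$
The last sum runs over the places $w$ of $R$ which do not lie over $S$ and at which $y^2$ is not a square.

(2) Let $A'$ be another ppav, with good reduction outside $S$, and let $\alpha'$ be a non-zero invariant $g$-form on it. Identify $A'[3]$ with $A[3]$ by an isomorphism of Galois modules, assuming that there is one. If $\alpha$ and $\alpha'$ generate the N\'eron forms outside $S$, then
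$$\prt(A)+\prt(A')=\sum_{v\in S}\big(\delta_{K_v}(A,\alpha,y)+\delta_{K_v}(A',\alpha',y)\big),$$
and each term on the right is independent of $y$.
\end{corollary}

\begin{proof}
At $v\notin S$ the scheme $A[3]$ is unramified, so there is an integral framing $(\alpha_0,y_0)$. Write $\alpha=u\alpha_0$ and $y=sy_0$. The local term is then $(-3,u)+(y_0^2,s)$, and evaluating these tame symbols gives (1). In (2) the sums over $w$ for $A$ and $A'$ cancel. The independence of $y$ follows from Theorem \ref{main}(2).
\end{proof}

In a family the framing can be chosen once and for all. The local terms then depend on nothing but the local point.

\begin{corollary}\label{families}
Let $A$ be a ppav over a scheme $T$ of finite type over $\Z[1/6]$. There are a finite partition of $T$ into locally closed subschemes $T_i$, and functions $\delta_F:T(F)\to\Z/2$ for all local fields $F$, with the following properties. The function $\delta_F$ is locally constant on each $T_i(F)$ and vanishes on each $T_i(\OO_F)$. Moreover, $\prt(A_x)=\sum_v\delta_{K_v}(x)$ for every global field $K$ and every $x\in T(K)$.
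\end{corollary}

\begin{proof}
A framing at a generic point of $T_{red}$ extends to a neighborhood, with $\alpha$ and $y$ invertible there. Apply noetherian induction and Theorem \ref{main}.
\end{proof}

To illustrate these results, let $K$ be the function field of a curve over $\F_q$, and let $A$ have good reduction everywhere. Then $S$ can be empty. The algebra $R(\sqrt{y^2})$ is unramified over $R$, the divisor of $y^2$ has the form $2\mathfrak a$, and Corollary \ref{explicit}(1) becomes
\begin{equation}\label{ff}
\prt(A)=\epsilon_q\deg\omega+\mathrm{Art}(\mathfrak a).
\end{equation}
Here $\omega$ is the Hodge line bundle, and $\epsilon_q$ is $1$ or $0$ according as $q\equiv2$ or $1$ modulo $3$. The term $\mathrm{Art}(\mathfrak a)\in\Z/2$ is the Artin symbol of $\mathfrak a$ in the quadratic extension, summed over the factors of $R$.

Theorem \ref{main} is deduced from our solution of Problem T. In Section \ref{theta} we attach to a ppav over any base two classes in $H^3(-,\Z/2)$. The first, $e(A)$, is the obstruction mentioned above. The second, $t(A[3])$, is built from the $3$-torsion by a transfer.

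\begin{theorem}\label{identity}
(1) For every $g\geq1$, the universal ppav over $\A_g/\Z[1/6]$ satisfies
$$e(A)=t(A[3])+(-3)\cup c_1(\omega).$$
(2) For $g\geq2$ the class $e(A)$ is non-zero, already on the complex fiber of $\A_g$.
\end{theorem}

The idea that square classes of central values are governed by the third cohomology of symplectic groups is due to Abdurrahman and Venkatesh \cite{AV}. They prove a formula of this kind for unramified local systems on curves over finite fields, under hypotheses which leave the factor $2$ undetermined. They also propose to explain the theorem of Poonen and Stoll by the vanishing of such a class on the moduli stack of curves, and they check the vanishing over $\C$ by means of stable cohomology. We follow this suggestion, working on $\A_g$, where the class does not vanish. The torsor of theta characteristics, from which $e(A)$ is made, was studied in \cite{PS,PR,Mo}. Artin symbols like the one in (\ref{ff}) are known to compute cubes of unramified quadratic characters \cite{BCG,AC}.

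Two limits of Theorem \ref{main} should be stated. First, at the places in $S$ we construct $\delta$ as the value of a universal Brauer class, and we give no closed expression for it. Second, Theorem \ref{identity}(2) shows that the framing cannot be omitted from this construction. We do not exclude that some other construction gives local terms attached to unframed ppavs.

\section{Theta torsors and $3$-torsion}\label{theta}

All schemes and Deligne--Mumford stacks below lie over $\Z[1/6]$. Cohomology is \'etale, and its coefficients are $\Z/2=\mu_2$ unless others are shown. The Kummer class of a unit $u$ is $(u)\in H^1$, and that of a line bundle $L$ is $c_1(L)\in H^2$.

\subsection{Lifts}
Let $f:X\to T$ be a smooth map with geometrically connected fibers. In our applications it will be a family of curves, a torsor under an abelian scheme or a torus, or a fiber product of such torsors. Its Leray spectral sequence has a differential
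$$d_2:H^1(T,R^1f_*\Z/2)\to H^3(T).$$
We call $b\in H^2(X)$ a \emph{lift} of $\xi\in H^1(T,R^1f_*\Z/2)$ if $b$ vanishes on the geometric fibers and its image in $E_\infty^{1,1}$ is $\xi$. We will use the following formal properties.
\begin{itemize}
\item The class $\xi$ has a lift if and only if $d_2\xi=0$. Two lifts differ by an element of $f^*H^2(T)$.
\item Lifts and $d_2$ are compatible with pullback. In particular, $d_2=0$ if $f$ has a section.
\item For a fiber product $X\times_TX'$ the sheaf $R^1$ is the direct sum of the two sheaves $R^1$, and $d_2(\xi,\xi')=d_2\xi+d_2\xi'$.
\end{itemize}

\subsection{The class $e$}
Let $A$ be a ppav over $T$. We identify $A$ with its dual by the polarization. The classes of line bundles which induce the polarization form an $A$-torsor $\pi:P\to T$. The symmetric ones form an $A[2]$-torsor, whose class
$$c\in H^1(T,A[2])$$
maps to $[P]\in H^1(T,A)$. Since $\Pic^0_{P/T}=A$, we have $R^1\pi_*\Z/2=A[2]$. We define
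$$e(A)=d_2(c)\in H^3(T).$$

\begin{lemma}\label{additive}
We have $e(A\times A')=e(A)+e(A')$, and $e(E)=0$ for every elliptic curve $E$ over $T$.
\end{lemma}

\begin{proof}
The torsor of $A\times A'$ is $P\times_TP'$, and its class is $(c,c')$. For an elliptic curve, the line bundle of the zero section is a section of $P$.
\end{proof}

\subsection{The Cassels--Tate pairing}
We need three known facts.
\begin{enumerate}
\item[(CT1)] Over a local field $F$, the torsor $P$ has an $F$-point \cite[Lemma 1]{PS}. Hence $[P]\in\Sha(A)$ over a global field.
\item[(CT2)] Over a global field, $\prt(A)=0$ if and only if the Cassels--Tate pairing $\langle[P],[P]\rangle\in\frac12\Z/\Z$ vanishes \cite[Theorem 8]{PS}.
\item[(CT3)] Let $X$ be an $A$-torsor with points $p_v\in X(K_v)$ for all $v$, and let $a\in\Sha(A)$. Suppose that $\beta\in\Br(X)$ becomes trivial over $K^{sep}$, and that $\beta$ and $a$ have the same image in $H^1(K,\Pic X_{K^{sep}})$. Then $\langle[X],a\rangle=\pm\sum_v\inv_v\beta(p_v)$. This is the homogeneous space definition of the pairing; see \cite[\S3]{PS} and \cite{Ma}.
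\end{enumerate}
We identify $H^2(F)=\Br(F)[2]$ with a subgroup of $\Z/2$ by the invariant map, for every local field $F$.

\begin{lemma}\label{BM}
Let $b\in H^2(P)$ be a lift of $c$.

(1) Over a local field $F$, the value $b(p)\in\Z/2$ does not depend on $p\in P(F)$.

(2) Over a global field, $\prt(A)=\sum_v b(p_v)$ for any points $p_v\in P(K_v)$.
\end{lemma}

\begin{proof}
Let $\beta$ be the image of $b$ in $\Br(P)$. It becomes trivial over the separable closure. By naturality of the spectral sequence with respect to $\mu_2\subset\G_m$, its image in $H^1(\Pic P_{sep})$ is that of $[P]$. Over a local field this image is zero by (CT1), so $\beta$ is constant. Statement (2) follows from (CT2) and (CT3).
\end{proof}

\subsection{The class $t$}
Let $V$ be a local system of finite-dimensional $\F_3$-vector spaces on $T$, and let $\rho:\PP(V)\to T$ be the finite \'etale cover which parametrizes its lines. The double cover $V\setminus\{0\}\to\PP(V)$ has a class $\chi\in H^1(\PP(V))$. The odd functions on it form a line bundle $L$ on $\PP(V)$. Using the transfer along $\rho$, we define
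$$t(V)=\cor\big(\chi\cup c_1(L)\big)\in H^3(T).$$
Over $\C$ we have $c_1(L)=\chi^2$. There $t(V)=\cor(\chi^3)$ is the pullback of a cohomology class of the group $GL(V)$, which we also denote by $t$.

\begin{lemma}\label{line}
If $N$ has rank one, then $t(V\oplus N)=t(V)+t(N)$. If $N$ is defined over $\Z[1/6]$, then $t(N)=0$.
\end{lemma}

\begin{proof}
We have $\PP(V\oplus N)=\PP(V)\sqcup\Hom(N,V)$. The second piece has odd degree over $T$, and on it the tautological line is the pullback of $N$. Its contribution is therefore $t(N)$. The last statement holds because $\Pic\Z[1/6]=0$.
\end{proof}

\section{The obstruction over the complex numbers}\label{topology}

In this section we compute $e$ on the complex fiber of $\A_g$, whose cohomology is that of the discrete group $\Sp_{2g}(\Z)$.

\subsection{Cohomology of symplectic groups}
Write $\Sp(\Lambda)$ for the union of the groups $\Sp_{2g}(\Lambda)$. We use the following results.
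\begin{enumerate}
\item[(S1)] For $g\geq4$ we have $H_1(\Sp_{2g}(\Z),\Z)=0$ and $H_2(\Sp_{2g}(\Z),\Z)=\Z$, and the Chern class of the Hodge line bundle generates $H^2(\Sp_{2g}(\Z),\Z)$ \cite[Theorems 5.1 and 5.4]{Pu}.
\item[(S2)] In each fixed degree, the homology of $\Sp_{2g}(\Z)$ and of $\Sp_{2g}(\F_3)$ stabilizes as $g$ grows \cite{MK}.
\item[(S3)] $H^1(\Sp(\F_3))=H^2(\Sp(\F_3))=0$ and $H^3(\Sp(\F_3))=\Z/2$ \cite{FP}.
\item[(S4)] After $2$-completion, reduction modulo $3$ gives a homotopy fibration
$$Sp/U\to B\Sp(\Z[1/2])^+\to B\Sp(\F_3)^+$$
\cite[\S2, Theorem A]{BK}.
\item[(S5)] The map $B\Sp(\Z)^+\to B\Sp(\Z[1/2])^+$ is a $2$-local equivalence. This is the symplectic case of the Berrick--Karoubi conjecture for $\Z$, proved in \cite{CDH}.
\end{enumerate}

\begin{proposition}\label{H3}
For $g$ large, $H^3(\Sp_{2g}(\Z))$ is generated by $t$.
\end{proposition}

\begin{proof}
The space $Sp/U$ is a union of complex Lagrangian Grassmannians, so it has no cohomology in odd degrees. By (S3), the only non-zero term of total degree $3$ in the Serre spectral sequence of (S4) is $E_2^{3,0}$. Together with (S5) and (S2), this shows that
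$$\Z/2=H^3(\Sp_{2g}(\F_3))\to H^3(\Sp_{2g}(\Z))$$
is onto for $g$ large.

It remains to see that $t\neq0$ on $\Sp_{2g}(\F_3)$. Restrict it to the quaternion group $Q_8\subset SL_2(\F_3)$, acting on one hyperbolic plane. By Lemma \ref{line} we may ignore the other coordinates. The group $Q_8$ permutes the four lines of the plane transitively, and the stabilizer $\{\pm1\}$ of a line acts on it non-trivially. So $t$ restricts to the transfer of the generator of $H^3(\{\pm1\})$. This is the transfer of the top class along the covering $S^3/\{\pm1\}\to S^3/Q_8$, and it is the non-zero element of $H^3(Q_8)=H^3(S^3/Q_8)$.
\end{proof}

\subsection{A surface bundle over the torus}
Let $\Sigma$ be a closed oriented surface of genus two, and let $\Mod_2$ be its mapping class group. Choose an annulus $[-1,1]\times\mathbb R/2\pi\Z$ which separates $\Sigma$ into two one-holed tori. Let $\sigma$ be an orientation preserving involution which exchanges these tori and acts on the annulus by $(x,\theta)\mapsto(-x,-\theta)$. Let $\tau$ be the Dehn twist $(x,\theta)\mapsto(x,\theta+f(x))$, where $f=0$ near $-1$ and $f(x)+f(-x)=2\pi$. The diffeomorphisms $\sigma$ and $\tau$ commute. They therefore define a $\Sigma$-bundle $Y\to T^2$ and a map $T^2\to B\Mod_2$.

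\begin{lemma}\label{torus}
(1) The image of $[T^2]$ in $H_2(\Mod_2,\Z)$ is zero.

(2) The vertical tangent bundle of $Y$ has no spin structure.
\end{lemma}

\begin{proof}
(1) We have $H_2(\Mod_2,\Z)=\Z/2$; see \cite{BC,KS}. Consider the map $\Mod_2\to\Sp_4(\F_2)\cong S_6$ given by the action on the Weierstrass points. The twists along two disjoint, non-isotopic, non-separating curves go to disjoint transpositions. The lifts of these to a Schur double cover of $S_6$ do not commute, so the torus which they define is non-zero in $H_2(S_6,\Z)$. Hence $H_2(\Mod_2,\Z)\to H_2(S_6,\Z)$ is injective. Since $\tau$ maps to the identity of $S_6$, the image of $[T^2]$ in $H_2(S_6,\Z)$ is zero.

(2) Such a structure would give a spin structure on $\Sigma$, viewed as a double cover of the oriented frame bundle, together with commuting lifts $\tilde\sigma$ and $\tilde\tau$. Over each of the two one-holed tori $\tau$ is the identity, so $\tilde\tau$ is multiplication by a sign.

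Take an arc crossing the annulus, framed by $(\partial_x,\partial_\theta)$. Up to homotopy, its image under $\tau$ differs from it by the core circle with its normal and tangent frame. The core circle bounds in $\Sigma$, so this framed loop does not lift to a closed loop. The two signs are therefore opposite. Since $\sigma$ exchanges the two tori, we get $\tilde\sigma\tilde\tau\tilde\sigma^{-1}=-\tilde\tau$, a contradiction.
\end{proof}

{\bf Proof of Theorem \ref{identity}(2):}
By Lemma \ref{additive} it is enough to treat $g=2$, since we can multiply by a power of a fixed elliptic curve. Suppose that $e=0$ on $\A_{2,\C}$, and let $b\in H^2(P)$ be a lift of $c$.

Let $h:\mathcal C\to\M_2$ be the universal curve of genus two over $\C$. Over $\M_2$, Riemann's theorem identifies $P$ with $\Pic^1_{\mathcal C/\M_2}$, and it identifies the symmetric line bundles with the theta characteristics. The Abel map $j:\mathcal C\to P$ induces the standard isomorphism on the first cohomology of the fibers. So $j^*b$ is a lift of the class of the torsor of theta characteristics.

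Let $\Omega$ be the relative canonical bundle. The class $c_1(\Omega)$ is that of the gerbe of square roots of $\Omega$. It vanishes on the fibers, and its image in $H^1(\M_2,R^1h_*\Z/2)$ is the torsor of isomorphism classes of these square roots. Thus it is a lift of the same class, and
\begin{equation}\label{twolifts}
j^*b+c_1(\Omega)=h^*x\quad\text{for some }x\in H^2(\M_2)=H^2(\Mod_2).
\end{equation}

We pull (\ref{twolifts}) back to $Y$. The right side becomes zero by Lemma \ref{torus}(1). The twist $\tau$ acts trivially on homology, so the map $T^2\to B\Sp_4(\Z)$ factors up to homotopy through the circle $S^1$ with monodromy $\sigma$. On this circle $c=0$, because $\sigma$ preserves the unique theta characteristic which is odd on both one-holed tori. Over the circle, $b$ is therefore a lift of zero, and so it comes from $H^2(S^1)=0$. Hence $j^*b$ vanishes on $Y$.

It follows that $c_1(\Omega)$, which is the second Stiefel--Whitney class of the vertical tangent bundle, vanishes on $Y$. This contradicts Lemma \ref{torus}(2). \qed

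\medskip
By Proposition \ref{H3}, the only possible non-zero element of $H^3(\Sp_{2g}(\Z))$ for large $g$ is $t$. This gives the following.

\begin{corollary}\label{geometric}
For $g$ large, $e(A)=t(A[3])$ on $\A_{g,\C}$.
\end{corollary}

\section{The obstruction over $\Z[1/6]$ and the local terms}\label{arithmetic}

In this section we prove Theorems \ref{identity}(1) and \ref{main}. Put $B=\Spec\Z[1/6]$.

Let $E$ be the Fermat cubic over $B$, with origin $(1:-1:0)$. Its three rational flexes form a subgroup $\Z/3$, and the flexes $(1:-\zeta:0)$ with $\zeta^3=1$ form a subgroup $\mu_3$. Thus $E[3]\cong\Z/3\oplus\mu_3$. The Hodge bundle of $E$ is trivial. By Lemmas \ref{additive} and \ref{line},
\begin{equation}\label{stable}
e(A),\ t(A[3])\ \text{and}\ c_1(\omega)\ \text{are unchanged when $A$ is replaced by }A\times E.
\end{equation}

{\bf Proof of Theorem \ref{identity}(1):}
By (\ref{stable}) we may assume that $g$ is large. Let $f:\A_g\to B$ be the structure map.

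The sheaves $R^if_*\Z/2$ are locally constant, with stalks $H^i(\Sp_{2g}(\Z))$. Indeed, the finite \'etale Galois cover of $\A_g$ given by level $3$ structures is the complement of a relative normal crossings divisor in a smooth proper algebraic space over $B$ \cite[Ch.~IV]{FC}. Its higher direct images are therefore locally constant and commute with base change \cite{Il}. The Hochschild--Serre spectral sequence transfers both properties to $f$.

By (S1), $R^1f_*\Z/2=0$, and $R^2f_*\Z/2$ is the constant sheaf generated by $c_1(\omega)$. By Corollary \ref{geometric}, the class $e(A)+t(A[3])$ has zero image in $H^0(B,R^3f_*\Z/2)$. The Leray spectral sequence of $f$ now gives
$$e(A)+t(A[3])=a\cup c_1(\omega)+a',\qquad a\in H^1(B),\quad a'\in H^3(B).$$
Restricting to the point $E^g\in\A_g(B)$ and using (\ref{stable}), we find $a'=0$.

To find $a$, consider the classifying stack $T$ of $\mu_2$ over $B$. Let $\eta\in H^1(T)$ be the universal class and $L_\eta$ the associated line bundle. Then $H^*(T)=H^*(B)[\eta]$, and $c_1(L_\eta)$ is a monic quadratic polynomial in $\eta$. Let $E^\eta$ be the universal quadratic twist of $E$, and put $A=E^\eta\times E^{g-1}$. Then $e(A)=0$ and $c_1(\omega)=c_1(L_\eta)$.

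The local system $E^\eta[3]$ is the sum of two lines, with characters $\eta$ and $\eta+(-3)$. Both associated line bundles are isomorphic to $L_\eta$. By Lemma \ref{line},
$$t(A[3])=\eta\cup c_1(L_\eta)+\big(\eta+(-3)\big)\cup c_1(L_\eta)=(-3)\cup c_1(L_\eta).$$
Hence $a=(-3)$. \qed

\medskip
Now fix $g\geq1$, and let $q:X\to\A_g$ be the stack of framed ppavs. It parametrizes a trivialization $\alpha$ of $\omega$ together with a trivialization $y$ of the line bundle $L$ on $\PP(A[3])$. It is a torsor under the product of $\G_m$ and the Weil restriction of $\G_m$ along $\rho$. Therefore
$$R^1q_*\Z/2=\Z/2\oplus\rho_*\Z/2.$$
Consider the class
$$\kappa=\big((-3),\chi\big)\in H^1(\A_g)\oplus H^1(\PP(A[3]))=H^1(\A_g,R^1q_*\Z/2).$$

\begin{lemma}\label{kappa}
(1) $d_2\kappa=(-3)\cup c_1(\omega)+t(A[3])$.

(2) Let $(A,\alpha,y)$ be a framed ppav over a field $F$. Use the coordinates $(u,s)\mapsto(u\alpha,sy)$ on the fiber $X_A$ of $q$. Then the class
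$$\gamma=(-3)\cup(u)+\cor_{R/F}\big((y^2)\cup(s)\big)\in H^2(X_A)$$
is a lift of $\kappa$.
\end{lemma}

\begin{proof}
Let $N$ be a line bundle on some base, and let $r:N^*\to$ (base) be its $\G_m$-torsor of trivializations. The sheaf $R^1r_*\Z/2$ has a generator $z$ with $d_2z=c_1(N)$. Hence $d_2(a\cdot z)=a\cup c_1(N)$ for every class $a$ of degree one on the base. If $N$ is trivial and $s$ is the fiber coordinate, then $a\cup(s)$ is a lift of $a\cdot z$. Taking $N=\omega$ and $a=(-3)$ accounts for the first terms in (1) and (2).

Next let $q':X'\to\A_g$ parametrize $y$ alone, and take $N=L$. There is an evaluation map $\PP(A[3])\times_{\A_g}X'\to L^*$. Pullback along it, followed by transfer to $X'$, defines a morphism
$$\rho_*Rr_*\Z/2\to Rq'_*\Z/2.$$
Working \'etale locally, where $\rho$ is split, we see that this morphism is the trace in degree $0$ and the identification with $\rho_*\Z/2$ in degree $1$. Apply it to $\chi\cdot z$. This gives the second terms, since $\chi=(y^2)$ over $R$.
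\end{proof}

{\bf Proof of Theorem \ref{main}:}
Put $Z=P\times_{\A_g}X$. By Lemma \ref{kappa}(1) and Theorem \ref{identity}(1), the class $(c,\kappa)$ for the map $Z\to\A_g$ satisfies
$$d_2(c,\kappa)=e(A)+t(A[3])+(-3)\cup c_1(\omega)=0.$$
We choose a lift $b\in H^2(Z)$ of $(c,\kappa)$, once for each $g$.

Let $(A,\alpha,y)$ be a framed ppav over a field $F$. The restriction of $b$ to $P_A\times\{(\alpha,y)\}$ is a lift of $c$, which we denote by $b_{\alpha,y}$. If $F$ is a local field, we define
$$\delta_F(A,\alpha,y)=b_{\alpha,y}(p)\in\Z/2,\qquad p\in P_A(F).$$
A point $p$ exists by (CT1), and the value is independent of $p$ by Lemma \ref{BM}(1). It depends only on the isomorphism class of $(A,\alpha,y)$, because $b$ is defined on the stack $Z$. We now verify the four properties, beginning with (3).

(3) An integral framing defines an $\OO_F$-point of $X$. The torsor $P$ has a point over the residue field by Lang's theorem, and hence over $\OO_F$ by smoothness. The value of $b$ at the resulting point of $Z$ lies in $H^2(\OO_F)=0$.

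(1) This is Lemma \ref{BM}(2), applied to $b_{\alpha,y}$ over $K$. The framing is integral at almost all places, so almost all terms vanish by (3).

(2) On $P_A\times X_A$, both $b$ and $b_{\alpha,y}+\gamma$ are lifts of $(c,\kappa)$, by Lemma \ref{kappa}(2). They therefore differ by an element of $H^2(F)$. This element is zero, because the two classes agree at a point $p\in P_A(F)$ when $u=s=1$. Evaluating at $(p,u,s)$ gives the formula, since corestriction preserves local invariants.

(4) In a family, $P$ is smooth over the base. It therefore has a continuous local section on $F$-points near any given point. The value of a Brauer class is a locally constant function of the point, which proves the first assertion. The second follows from the behavior of the local invariant under restriction. \qed

\section{Examples}

We close with two examples. In the first, the framing is canonical and the rule of Theorem \ref{main}(2) can be checked by hand.

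\begin{example}\label{elliptic}
Let $E$ be an elliptic curve with an equation $y^2=f(x)$, where $f$ is a monic cubic. The form $dx/2y$ and the coordinate $y$ constitute a framing. The transfer of $\chi$ is a character of $GL_2(\F_3)$ which is non-trivial on $\mathrm{diag}(1,-1)$, so it is the determinant. By the Weil pairing, the norm of $y^2$ from $R$ to $F$ is therefore $-3$ times a square. For instance, if $f=x^3+k$, then this norm is $k(-3k)^3$.

A change of equation multiplies the framing by $(u^{-1},u^3)$. By Theorem \ref{main}(2), it changes $\delta_F$ by
$$(-3,u)_F+(y^2,u)_R=(-3,u)_F+(-3,u)_F=0.$$
So the local term of an elliptic curve does not depend on its equation. It vanishes when $E$ has good reduction and the residue characteristic is at least $5$.
\end{example}

The second example shows that the terms of Poonen and Stoll can also be non-zero at places of good reduction of $A$.

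\begin{example}\label{genus2}
Let $p\geq5$ be a prime, and let $d$ be an integer which is a non-residue modulo $p$. Consider the curve of genus two
$$C:\quad y^2=p\,f(x),\qquad f(x)=\big((x-\sqrt d)^3+p^3\big)\big((x+\sqrt d)^3+p^3\big)\in\Z[x].$$
We have $f\equiv(x^2-d)^3$ modulo $p$. In an extension of $\Q_p$ of odd degree, $p$ has odd valuation and $d$ remains a non-residue, so every value of $f$ has even valuation. Thus $C$ has no point of odd degree over $\Q_p$, and $p$ is deficient.

On the other hand, the substitutions $x=\pm\sqrt d+px'$, $y=p^2y'$ show that over the unramified extension $\Q_p(\sqrt d)$ the curve reduces to a union of two elliptic curves. Its Jacobian therefore has good reduction at $p$, and $\delta_{\Q_p}$ vanishes for an integral framing.

The two local formulas thus distribute the same total differently among the places. In particular, let $C$ be a curve over a global function field whose Jacobian has good reduction everywhere. Then the parity of the number of deficient places of $C$ equals the right side of (\ref{ff}). That side involves only the Hodge bundle and the $3$-torsion of the Jacobian.
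\end{example}

\end{document}
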